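# SMOOTH SUPERPOSITIONS AND THE EQUATION OF DEGREE SEVEN

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

Let $f$ be a function defined near a point $P\in\mathbb R^m$. We say that $f$ is a **superposition** of functions of $d$ variables near $P$ if on some neighborhood of $P$ there are functions $g_1,\dots,g_\ell=f$, each of the form $g_j=\varphi_j(u_1,\dots,u_d)$, where the arguments $u_k$ are chosen from the coordinates and the functions $g_i$ with $i<j$. (We also allow $g_j$ to be the sum or product of two such arguments. This matters only when $d=1$.) The number $\ell$ is the **length** of the superposition. The superposition is **smooth** if each $\varphi_j$ is of class $C^\infty$ on an open set containing the values of its arguments. Superpositions of class $C^r$, analytic superpositions, and holomorphic superpositions near a point of $\mathbb C^m$ are defined similarly.

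In his thirteenth problem [8], Hilbert conjectured that a root of the equation
$$
T^7+xT^3+yT^2+zT+1=0
$$
is not a superposition of continuous functions of two variables. Arnold [2] and Kolmogorov [12] refuted this by showing that every continuous function on a cube is such a superposition. The functions that they use are not smooth, however, and so there remains the question of whether Hilbert's conjecture is correct for smooth or analytic superpositions.

It is known that *some* functions have no such representation. Hilbert observed this for analytic functions of three variables, and Vitushkin proved the corresponding statement for each class $C^r$ with $r\ge1$. (See [19] for a survey.) Ostrowski [16] gave an explicit function of two variables that is not an analytic superposition of functions of one variable, and Stepanova [18] found examples that satisfy algebraic differential equations. None of these results applies to Hilbert's equation. As far as we know, in fact, no analytic branch of any algebraic function has been shown not to be an analytic superposition of functions of two variables. Our main result is that the root of Hilbert's equation is not even a smooth one.

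**THEOREM A.** *Let $\rho=-(256/25)^{1/7}$, and let*
$$
P=\Big(-\tfrac{35}{64}\rho^4,\ -\tfrac7{32}\rho^5,\ -\tfrac{35}{256}\rho^6\Big)\approx(-2.07,\ 1.15,\ -1.00).
$$
*For $(x,y,z)$ near $P$, the polynomial $T^7+xT^3+yT^2+zT+1$ has exactly one negative root $f(x,y,z)$, and $f$ is real analytic. The function $f$ is not a smooth superposition of functions of two variables near $P$.*

No bound is placed on the length, and the functions $\varphi_j$ need not be algebraic or even analytic. Theorem A is the case $m=3$ of the following.

**THEOREM B.** *For every $m\ge2$, there is a point $P\in\mathbb R^m$ near which the polynomial*
$$
T^{2m+1}+a_mT^m+\cdots+a_1T+1
$$
*has exactly one negative root. This root is a real analytic function of $a_1,\dots,a_m$, and it is not a smooth superposition of functions of $m-1$ variables near $P$.*

For the general polynomial we can do somewhat better. Recall that the **essential dimension** $\operatorname{ed}(S_k)$ of the symmetric group is the least transcendence degree over $\mathbb C$ of an $S_k$-invariant subfield of $\mathbb C(s_1,\dots,s_k)$ on which $S_k$ acts faithfully. Buhler and Reichstein [4] proved that $\operatorname{ed}(S_k)\ge\lfloor k/2\rfloor$.

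**THEOREM C.** *Let $n\ge4$, and let $P\in\mathbb R^n$ be the point at which $T^n+a_1T^{n-1}+\cdots+a_n$ becomes $T^{n-1}(T-1)$. Let $f$ be the analytic root with $f(P)=1$. If $f$ is a smooth superposition of functions of $d$ variables near $P$, then*
$$
d\ \ge\ \operatorname{ed}(S_{n-1})+1\ \ge\ n/2 .
$$

This bound is exact for $n=4$ and $n=5$. Finally, if the length is prescribed, then finitely many derivatives suffice in Theorem A.

**THEOREM D.** *For every $\ell$ there is an integer $r$ such that the function $f$ of Theorem A is not a $C^r$ superposition of functions of two variables of length at most $\ell$ near $P$.*

These theorems should be distinguished from the form of Hilbert's problem that concerns resolvent degree [7]. There one uses many-valued algebraic functions that may branch anywhere, and it is still unknown whether functions of one variable always suffice [17]. We do not settle that question. Our results concern neighborhoods of a particular point, and hence every domain containing that point. For algebraic formulas they show that a solution of Hilbert's equation by functions of two variables, if one exists, must involve an auxiliary function that branches at $P$, although $f$ itself does not.

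The closest earlier results on algebraic functions are of two kinds. Arnold [3] and Lin [15] obtained lower bounds for superpositions that represent an entire algebraic function without superfluous values or branch points. Khovanskii [11] used local monodromy to show that near the origin, the root of $T^5+aT+b$ is not a superposition of analytic functions and algebroidal functions of one variable, division being excluded. (Abhyankar [1] has a result of the same type.) Khovanskii's obstruction is the branching of the function to be represented. Our functions do not branch at $P$, and the obstruction comes from the *other* roots: in Theorem A, the remaining six roots collide in three pairs.

Several of the ideas in the proofs have been used before. Bounding a number of parameters by means of a local Galois group goes back to Chebotarev [6], and for a single change of variables this is carried out in [4] and [5]. To handle a whole tower of extensions, we intersect its terms with a splitting field, as one does in proving that certain real roots cannot be expressed by real radicals. (See Isaacs and Moulton [10, Sections 3 and 4].) Here a field of power series takes the place of $\mathbb R$, and the local Galois group takes the place of complex conjugation. Transcendental functions are controlled by the standard fact that a differential field is linearly disjoint from new constants.

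## 2. Fields of power series.

Write $R=\mathbb C[[x_1,\dots,x_m]]$, and let $\mathfrak m$ be its maximal ideal. Let $\Omega$ be the field of fractions of $R$, fix an algebraic closure $\overline\Omega$, and put $K_0=\mathbb C(x_1,\dots,x_m)$. Subfields of $\overline\Omega$ are always assumed to contain $\mathbb C$, and $\overline C$ denotes the algebraic closure in $\overline\Omega$ of a subfield $C$.

The partial derivatives $\partial_i=\partial/\partial x_i$ extend uniquely to commuting derivations of $\overline\Omega$, and we write $\nabla w=(\partial_1w,\dots,\partial_mw)$. A subfield is **differential** if it is mapped into itself by every $\partial_i$. The **rank** of a subfield $W$ is the dimension of the $\overline\Omega$-space spanned by the vectors $\nabla w$ for $w\in W$. (A field of small rank can have infinite transcendence degree.)

We shall sometimes estimate a rank using other variables. Suppose that $R$ is embedded in a ring $\mathbb C[[t_1,\dots,t_m]]\subseteq\overline\Omega$ by substituting for each $x_i$ a series without constant term. The chain rule $\partial/\partial t_k=\sum_i(\partial x_i/\partial t_k)\,\partial_i$ holds on $R$, and hence on $\overline\Omega$ by uniqueness of extension. Thus if $e$ elements of $W$ have linearly independent gradients with respect to the $t_k$, then $W$ has rank at least $e$.

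Next, we replace superpositions by something purely algebraic. An element $f\in\Omega$ is **$d$-accessible** if $f\in K_0(g_1,\dots,g_\ell)$ for some elements $g_j\in\Omega$ with the following property: for each $j$, there exist
$$
u_1,\dots,u_d\in K_0(g_1,\dots,g_{j-1})
$$
such that $\nabla g_j$ lies in the span of $\nabla u_1,\dots,\nabla u_d$. If at every step the elements $u_k$ can be chosen in $R$, then $f$ is **regularly $d$-accessible**.

**(2.1) LEMMA.** *Suppose that $f$ is a smooth or holomorphic superposition of functions of $d$ variables near $P$. Then the Taylor series of $f$, in coordinates $x_i$ centered at $P$, is regularly $d$-accessible.*

**Proof.** Taking Taylor series is a ring homomorphism from germs at $P$ into $R$, and it commutes with each $\partial_i$. If $g_j=\varphi_j(u_1,\dots,u_d)$, the chain rule expresses $\nabla g_j$ as a combination of the $\nabla u_k$ with smooth (or holomorphic) coefficients. The same relation therefore holds for the Taylor series. Sums and products lie in the field already generated, and they can be dropped from the list. ∎

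The next result describes the effect of a single step.

**(2.2) LEMMA.** *Let $K$ be a differential field with $K_0\subseteq K\subseteq\Omega$, and let $u_1,\dots,u_d\in K$. Let $E$ be the set of elements $w\in\Omega$ such that $\nabla w$ lies in the span of the $\nabla u_k$, and put $C=K\cap E$.*

*(a) The set $E$ is a field, the elements $u_k$ lie in $C$, and $\overline C$ has rank at most $d$.*

*(b) The compositum $KE$ is a differential field.*

*(c) Every element of $KE$ that is algebraic over $K$ lies in $K\overline C$.*

**Proof.** Let $\Delta$ be the set of derivations $\delta=\sum c_i\partial_i$ with $c_i\in K$ such that $\delta u_k=0$ for all $k$. The vectors $\nabla u_k$ have entries in $K$. By linear algebra, therefore, an element $w\in\overline\Omega$ is annihilated by $\Delta$ exactly when $\nabla w$ lies in their span. Thus $E$ is the common kernel of $\Delta$ in $\Omega$, and so it is a field. Clearly $u_k\in C$. A derivation that annihilates $C$ also annihilates $\overline C$, and (a) follows.

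For (b), we may discard some of the $u_k$ and assume that their gradients are linearly independent. Let $w\in E$, and choose $w_k\in\Omega$ so that
$$
\partial_iw=\sum_kw_k\,\partial_iu_k\qquad\text{for all } i .
$$
Since $\partial_j\partial_iw=\partial_i\partial_jw$, we have
$$
\sum_k\big(\partial_jw_k\,\partial_iu_k-\partial_iw_k\,\partial_ju_k\big)=0 .
$$
Given $\delta=\sum c_j\partial_j\in\Delta$, multiply by $c_j$ and sum over $j$. Because $\delta u_k=0$, we obtain $\sum_k(\delta w_k)\nabla u_k=0$, and so $\delta w_k=0$ for all $k$. Hence $w_k\in E$ and $\partial_iw\in KE$. As $K$ is differential, this proves (b).

We claim next that $K$ and $E$ are linearly disjoint over $C$. Otherwise, choose a shortest nontrivial relation $\sum b_ie_i=0$, where $b_i\in K$ and the elements $e_i\in E$ are linearly independent over $C$. We can assume that $b_1=1$. Applying $\delta\in\Delta$ gives the shorter relation $\sum(\delta b_i)e_i=0$, whose coefficients lie in $K$. Thus $\delta b_i=0$ for all $i$ and all $\delta$. Then $b_i\in K\cap E=C$, which is a contradiction.

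Now put $C'=E\cap\overline C$. By transitivity of linear disjointness, $KC'$ and $E$ are linearly disjoint over $C'$. Also, $C'$ is algebraically closed in $E$, and since the characteristic is zero, $E$ is a regular extension of $C'$. Regularity is preserved by a linearly disjoint extension of the ground field, and so $KE$ is regular over $KC'$. (For these two facts, see [14, Chapter VIII, Sections 3 and 4].) In particular, $KC'$ is algebraically closed in $KE$, and (c) follows. ∎

## 3. A necessary condition for accessibility.

Let $F\in K_0[T]$ be irreducible of degree exceeding $1$. We view the Galois group of $F$ over any field between $K_0$ and $\Omega$ as a group of permutations of the roots of $F$ in $\overline\Omega$. Write $G$ for the group over $K_0$, let $M$ be the splitting field of $F$ over $\Omega$, and put $D=\operatorname{Gal}(M/\Omega)$. Then $D\subseteq G$, and we call $D$ the **local group** of $F$. All of our theorems depend on the following result.

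**(3.1) THEOREM.** *Assume that $DN=G$ for every nontrivial normal subgroup $N$ of $G$, and suppose that $F$ has a $d$-accessible root.*

*(a) There is a $D$-invariant subfield $W\subseteq M$ of rank at most $d$ on which $D$ acts faithfully.*

*(b) If the root is regularly $d$-accessible, then $W$ can be chosen to contain a nonzero element of $\mathfrak m$.*

The hypothesis on normal subgroups holds if $G=S_n$ with $n\ge5$ and $D$ contains a transposition, since then $N\supseteq A_n$. It also holds if $G=S_n$ and $D$ is a point stabilizer, since every nontrivial normal subgroup of $S_n$ is transitive. These are the two cases that we shall need.

**Proof of Theorem 3.1.** Let $g_1,\dots,g_\ell$ be as in the definition of accessibility. We construct differential fields
$$
K_0\subseteq K_1\subseteq\cdots\subseteq K_\ell\subseteq\Omega
$$
with $g_1,\dots,g_j\in K_j$. Given $K_{j-1}$, the elements $u_k$ associated with $g_j$ lie in $K_{j-1}$, and Lemma 2.2 provides a field $E_j$ containing $g_j$. We set $K_j=K_{j-1}E_j$, which is differential by Lemma 2.2(b).

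Let $G_j$ be the Galois group of $F$ over $K_j$. Since $K_j\subseteq\Omega$, we have $D\subseteq G_j$ for every $j$. Now $G_0=G$ is transitive, while $G_\ell$ fixes a root, and so there is a least index $j\ge1$ with $G_j\ne G$. Write $K=K_{j-1}$, $E=E_j$ and $C=K\cap E$. Let $L$ be the splitting field of $F$ over $K$. Then $\operatorname{Gal}(L/K)=G$, and by the theorem on natural irrationalities,
$$
G_j=\operatorname{Gal}(L/L\cap KE).
$$

The field $K\overline C$ is a (possibly infinite) Galois extension of $K$, and hence $N=\operatorname{Gal}(L/L\cap K\overline C)$ is normal in $G$. By Lemma 2.2(c), we have $L\cap KE\subseteq L\cap K\overline C$, and so $N\subseteq G_j$. Thus $DN\subseteq G_j\ne G$, and our hypothesis forces $N=1$. In other words, $L\subseteq K\overline C$.

Put $W=L\cap\overline C$. Restriction is an isomorphism of profinite groups
$$
\operatorname{Gal}(K\overline C/K)\longrightarrow\operatorname{Gal}(\overline C/K\cap\overline C).
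$$
It carries $\operatorname{Gal}(K\overline C/L)$ onto a closed subgroup whose fixed field is $W$. An automorphism of $K\overline C$ that fixes $KW$ therefore fixes $L$, and we conclude that $L=KW$.

Since $G$ fixes $C$ elementwise, it leaves $W$ invariant, and since $L=KW$, its action on $W$ is faithful. Also $L\subseteq M$, and each element of $D$ restricts on $L$ to the element of $G$ that induces the same permutation of the roots. Thus $D$ acts faithfully on $W$. Finally, $W\subseteq\overline C$ has rank at most $d$ by Lemma 2.2(a), and (a) is proved.

For (b), take the elements $u_k$ in $R$. Those used at step $j$ lie in $C\subseteq W$. If they were all constant, we would have $E=\mathbb C$ and $K_j=K_{j-1}$, contrary to the choice of $j$. For some $k$, therefore, $u_k-u_k(0)$ is a nonzero element of $W\cap\mathfrak m$. ∎

## 4. Theorems A and B.

To apply Theorem 3.1, we need a lower bound for the rank of $W$. This is easily obtained when the local group is generated by independent sign changes.

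**(4.1) LEMMA.** *Suppose that $y_1,\dots,y_m$ generate $\mathfrak m$, and let $M=\Omega(\sqrt{y_1},\dots,\sqrt{y_m})$. Then $D=\operatorname{Gal}(M/\Omega)$ consists of all $2^m$ changes of sign of the square roots. Every $D$-invariant subfield $W\subseteq M$ on which $D$ acts faithfully has rank $m$.*

**Proof.** We have $R=\mathbb C[[y_1,\dots,y_m]]$. For nonzero $h\in R$, let $v(h)\in\mathbb Z^m$ be the lexicographically least exponent of a monomial in the $y_i$ that occurs in $h$. This extends to a valuation of $\Omega$ with residue field $\mathbb C$. The vectors $v(y_i)$ are independent modulo $2$, and so no nonempty product of distinct $y_i$ is a square in $\Omega$. The first assertion follows by Kummer theory.

Let $\chi_i$ be the character by which $D$ acts on $\sqrt{y_i}$. The $\chi_i$-eigenspace in $M$ is $\Omega\sqrt{y_i}$. Since $W$ is Galois with group $D$ over its fixed subfield, the normal basis theorem shows that $W$ contains a nonzero element of this eigenspace. Squaring it, we obtain
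$$
z_i=y_ih_i^2\in W,\qquad\text{where } 0\ne h_i\in\Omega .
$$

For nonzero $h\in\Omega$, put $\theta_k(h)=(y_k/h)\,\partial h/\partial y_k$. We claim that $\theta_k(h)$ lies in the valuation ring and that its residue is the $k$th coordinate $e_k$ of $v(h)$. For $h\in R$, this holds because $y_k\,\partial h/\partial y_k-e_kh$ involves only monomials of $h$ other than the least one. The general case follows since $\theta_k(h/h')=\theta_k(h)-\theta_k(h')$.

The residue of the matrix $(\theta_k(z_i))$ is therefore an integer matrix congruent to the identity modulo $2$. Its determinant is odd, and hence nonzero. The gradients of $z_1,\dots,z_m$ with respect to the $y_k$ are thus linearly independent, and $W$ has rank $m$. ∎

**(4.2) THEOREM.** *Let $m\ge2$ and $n\ge2m+1$, and let*
$$
F=T^n+a_mT^m+\cdots+a_1T+1 .
$$
*Suppose that when $(a_1,\dots,a_m)$ is specialized to $P\in\mathbb C^m$, this polynomial has $m$ double roots and $n-2m$ simple roots. View $F$ as a polynomial over $K_0$ by writing $a_i=P_i+x_i$. Then no root of $F$ in $\Omega$ is $(m-1)$-accessible.*

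**Proof.** Let $s_1,\dots,s_m$ be the double roots at $P$. By Hensel's lemma, $F$ is a product in $R[T]$ of $n-2m$ monic linear factors and $m$ monic quadratic factors $Q_j\equiv(T-s_j)^2 \pmod{\mathfrak m}$. Completing the square, we write
$$
Q_j=(T-s_j-b_j)^2-y_j,\qquad\text{with } b_j,y_j\in\mathfrak m .
$$
The factors other than $Q_j$ take unit values at $s_j$, and so
$$
\sum_{i=1}^m s_j^{\,i}x_i=F(s_j)=\epsilon_j\,(b_j^2-y_j)
$$
for some unit $\epsilon_j$ of $R$. The numbers $s_j$ are distinct and nonzero, and hence the $m$ linear forms on the left are independent. It follows that the $y_j$ span $\mathfrak m/\mathfrak m^2$, and so they generate $\mathfrak m$. Thus $F$ has distinct roots, and its splitting field over $\Omega$ is the field $M$ of Lemma 4.1. In particular, the local group $D$ contains a transposition.

We show next that $G$ is doubly transitive. Let $\alpha$ and $\beta$ be distinct roots of $F$. The equations $F(\alpha)=F(\beta)=0$ are linear in $a_1$ and $a_2$, with determinant $\alpha\beta(\beta-\alpha)\ne0$. They express $a_1$ and $a_2$ as rational functions of $\alpha,\beta,a_3,\dots,a_m$, by formulas that do not depend on the chosen pair. Hence
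$$
K_0(\alpha,\beta)=\mathbb C(\alpha,\beta,a_3,\dots,a_m).
$$
This field has transcendence degree $m$, and so the $m$ generators on the right are algebraically independent. If $(\alpha',\beta')$ is another pair of distinct roots, there is therefore an isomorphism that fixes $a_3,\dots,a_m$ and carries $(\alpha,\beta)$ to $(\alpha',\beta')$. It also fixes $a_1$ and $a_2$, and so it extends to an element of $G$, as wanted.

A doubly transitive group containing a transposition is the full symmetric group. Thus $F$ is irreducible, $G=S_n$ with $n\ge5$, and Theorem 3.1 applies. An $(m-1)$-accessible root would yield an invariant subfield of $M$ of rank less than $m$ on which $D$ acts faithfully, and this contradicts Lemma 4.1. ∎

It remains to find a real point at which the roots collide in the required way.

**(4.3) LEMMA.** *Let $m\ge1$, put $c_j=\binom{2j}{j}4^{-j}$, and let $q(T)=\sum_{j=0}^mc_jT^{m-j}$. Then $q$ has $m$ distinct roots, none of which lies in $[0,\infty)$, and $(T-1)q(T)^2-T^{2m+1}$ has degree at most $m$.*

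**Proof.** The polynomial $p(X)=\sum_{j=0}^mc_jX^j$ is a truncation of the binomial series for $(1-X)^{-1/2}$. Thus $(1-X)p(X)^2\equiv1 \pmod{X^{m+1}}$. Setting $X=1/T$ and multiplying by $T^{2m+1}$ gives the last assertion.

From the recurrence $2(j+1)c_{j+1}=(2j+1)c_j$, we obtain
$$
2(1-X)p'(X)-p(X)=-(2m+1)c_mX^m .
$$
A multiple root of $p$ would therefore be $0$. As $p(0)=1$, the roots of $p$ are distinct, and so are those of $q$. Finally, all coefficients of $q$ are positive, and so $q$ has no root in $[0,\infty)$. ∎

**Proof of Theorems A and B.** With the notation of Lemma 4.3, let $\rho$ be the negative real number such that $\rho^{2m+1}c_m^2=-1$. The real polynomial
$$
\rho^{2m+1}\,(T/\rho-1)\,q(T/\rho)^2
$$
has the form $T^{2m+1}+a_mT^m+\cdots+a_1T+1$, and we let $P$ be the corresponding point. Its roots are the simple root $\rho$ and $m$ double roots, none of which lies in $(-\infty,0]$. By continuity of roots and the implicit function theorem, there is exactly one negative root $f$ for real coefficients near $P$, and $f$ is real analytic.

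The Taylor series of $f$ is a root of $F$ in $R$, and by Theorem 4.2 it is not $(m-1)$-accessible. Theorem B now follows from Lemma 2.1.

For $m=3$, we have
$$
(T-1)\Big(T^3+\tfrac12T^2+\tfrac38T+\tfrac5{16}\Big)^2
=T^7-\tfrac{35}{64}T^3-\tfrac7{32}T^2-\tfrac{35}{256}T-\tfrac{25}{256}.
$$
Thus $\rho^7=-256/25$, and in the coordinates $(x,y,z)=(a_3,a_2,a_1)$, the point $P$ is the one given in Theorem A. ∎

## 5. Theorem C.

So far we have not used part (b) of Theorem 3.1. It is responsible for the term $+1$ in Theorem C. (The same phenomenon occurs in [13], where it is shown that the covariant dimension of a nontrivial finite group with trivial center exceeds its essential dimension by one.)

In this section, $n\ge4$ and $M$ is the field of fractions of $\mathbb C[[t_0,t_1,\dots,t_{n-1}]]$. The group $D=S_{n-1}$ acts on $M$ by fixing $t_0$ and permuting the other variables. For a nonzero series $w$, let $w^*$ be its homogeneous part of lowest degree, and let $\operatorname{ord}w$ be that degree. We extend these definitions to quotients, so that $w^*$ is a homogeneous rational function of degree $\operatorname{ord}w$. Then $\operatorname{ord}$ is a $D$-invariant valuation of $M$ with residue field
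$$
Z=\mathbb C(t_1/t_0,\dots,t_{n-1}/t_0),
$$
and the residue of an element $w$ of order $0$ is $w^*$. Note that $D$ acts on $Z$ by permuting $n-1$ independent variables.

**(5.1) LEMMA.** *Let $W$ be a $D$-invariant field with $\mathbb C\subseteq W\subseteq M$ on which $D$ acts faithfully, and assume that $W$ contains a nonzero element of positive order. Let $W_0\subseteq Z$ be the residue field of $W$, and let $e$ be its transcendence degree over $\mathbb C$.*

*(a) The group $D$ acts faithfully on $W_0$, and hence $e\ge\operatorname{ed}(S_{n-1})$.*

*(b) There are $e+1$ elements of $W$ whose gradients with respect to the $t_k$ are linearly independent.*

**Proof.** Choose $\pi\in W$ of least positive order. Every nonzero element of $W$ is then a power of $\pi$ times an element of order $0$. For $\sigma\in D$, define $\chi(\sigma)=(\sigma\pi/\pi)^*\in W_0^\times$, and observe that
$$
\chi(\sigma\tau)=\chi(\sigma)\,\sigma(\chi(\tau)).
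$$
Let $I$ be the kernel of the action of $D$ on $W_0$. The restriction of $\chi$ to $I$ is a homomorphism. Its values are thus roots of unity, and so they lie in $\mathbb C$.

We claim that $\chi$ is injective on $I$. If $\tau\in I$ and $\chi(\tau)=1$, then $(\tau w)^*=w^*$ for all nonzero $w\in W$, and so the only eigenvalue of $\tau$ on $W$ is $1$. But $\tau$ is a $\mathbb C$-linear operator of finite order, and hence $W$ is spanned by its eigenvectors. Thus $\tau$ acts trivially on $W$, and $\tau=1$.

Now let $\tau\in I$ and $\sigma\in D$, and put $\tau'=\sigma\tau\sigma^{-1}\in I$. Applying $\chi$ to the equation $\tau'\sigma=\sigma\tau$ gives $\chi(\tau')\chi(\sigma)=\chi(\sigma)\chi(\tau)$, and so $\tau'=\tau$. Hence $I$ is central in $S_{n-1}$. Since $n-1\ge3$, we have $I=1$, and (a) holds.

For (b), choose $w_1,\dots,w_e\in W$ of order $0$ with algebraically independent residues, and put $w_{e+1}=\pi$. As $\pi^*$ is homogeneous of positive degree, it is transcendental over $Z$. The rational functions $w_1^*,\dots,w_{e+1}^*$ are therefore algebraically independent. By the Jacobian criterion, the matrix $(\partial w_i^*/\partial t_k)$ has a nonzero minor $J$ of size $e+1$, and $J$ is homogeneous of degree $\sum_i(\operatorname{ord}w_i-1)$.

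Each difference $w_i-w_i^*$ has order exceeding $\operatorname{ord}w_i$, and differentiation lowers order by at most $1$. The corresponding minor of $(\partial w_i/\partial t_k)$ thus differs from $J$ by an element of order greater than that of $J$. It is therefore nonzero. ∎

**Proof of Theorem C.** Take $m=n$ in Sections 2 and 3, and write $a_i=P_i+x_i$. The general polynomial $F=T^n+a_1T^{n-1}+\cdots+a_n$ has Galois group $G=S_n$ over $K_0$. By Hensel's lemma,
$$
F=(T-1-t_0)\,Q,\qquad Q=T^{n-1}+b_1T^{n-2}+\cdots+b_{n-1},
$$
where $t_0$ and the $b_i$ lie in $\mathfrak m$. Multiplying out, we see that each $x_i$ is a polynomial without constant term in these $n$ elements. They therefore generate $\mathfrak m$, and $R=\mathbb C[[t_0,b_1,\dots,b_{n-1}]]$.

By the fundamental theorem on symmetric functions, we can identify $R$ with the ring of $S_{n-1}$-invariants in $\mathbb C[[t_0,\dots,t_{n-1}]]$ in such a way that $Q=\prod_{i\ge1}(T-t_i)$. Then $M$ is Galois over $\Omega$ with group $S_{n-1}$, and this group permutes the roots of $Q$ faithfully. Thus $M$ is the splitting field of $F$ over $\Omega$, and the local group is the point stabilizer $D=S_{n-1}$.

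By Lemma 2.1, the root $1+t_0$ is regularly $d$-accessible. Theorem 3.1 thus provides a field $W$ of rank at most $d$ that satisfies the hypotheses of Lemma 5.1. That lemma, together with the bound of Buhler and Reichstein, yields
$$
d\ \ge\ e+1\ \ge\ \operatorname{ed}(S_{n-1})+1\ \ge\ \Big\lfloor\frac{n-1}2\Big\rfloor+1\ \ge\ \frac n2 ,
$$
and the theorem is proved. ∎

## 6. Theorem D.

Theorem 4.2 excludes superpositions of formal power series, whether or not they converge. This allows us to pass to finite differentiability by a compactness argument.

**Proof of Theorem D.** By the **pattern** of a superposition, we mean its length together with the record of which coordinates and earlier functions serve as the two arguments at each step. There are only finitely many patterns of bounded length. If the theorem is false, therefore, some one pattern, of length $\ell$ say, is realized by a $C^r$ superposition equal to $f$ near $P$ for every $r$. (The superposition and the neighborhood may depend on $r$.)

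Let $A$ be the polynomial ring over $\mathbb C$ in indeterminates $c_{j\mu\nu}$, where $1\le j\le\ell$ and $\mu,\nu\ge0$. Following the pattern, define series $g_j\in A[[x_1,x_2,x_3]]$ recursively by
$$
g_j=\sum_{\mu,\nu}c_{j\mu\nu}\,\big(u-u(0)\big)^\mu\big(v-v(0)\big)^\nu ,
$$
where $u$ and $v$ are the prescribed coordinates or earlier series. Let $\hat f$ be the Taylor series of $f$ at $P$. Let $I_r$ be the ideal of $A$ generated by the coefficients of the terms of degree at most $r$ in $g_\ell-\hat f$.

A $C^r$ superposition gives a common zero of $I_r$. To see this, take for $c_{j\mu\nu}$ the Taylor coefficient of $\varphi_j$ at the appropriate point when $\mu+\nu\le r$, and take $0$ otherwise. Each ideal $I_r$ is thus proper, and since these ideals form a chain, they all lie in one maximal ideal $I$.

The field $A/I$ has at most countable dimension over $\mathbb C$. It contains no transcendental element $\theta$, since otherwise the elements $1/(\theta-c)$ for $c\in\mathbb C$ would be linearly independent. Hence $A/I=\mathbb C$.

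Reducing modulo $I$, we obtain series $g_1,\dots,g_\ell\in R$ with $g_\ell=\hat f$. By the chain rule for formal series, each $\nabla g_j$ lies in the span of the gradients of its two arguments. Thus $\hat f$ is $2$-accessible, and this contradicts Theorem 4.2. ∎

## 7. Examples and further remarks.

The definition of accessibility permits division by functions that vanish at $P$. Theorem 4.2 therefore gives the following precise form of the statement about algebraic formulas in the introduction.

**(7.1) COROLLARY.** *Let $\mathbb C(x,y,z)=L_0\subseteq L_1\subseteq\cdots\subseteq L_\ell$ be fields of germs of meromorphic functions at the point $P$ of Theorem A. Suppose that $L_j=L_{j-1}(g_j)$, where $g_j$ is algebraic over $\mathbb C(u_j,v_j)$ for some $u_j,v_j\in L_{j-1}$. Then Hilbert's equation has no root in $L_\ell$.*

**Proof.** Taylor expansion embeds the field of meromorphic germs in $\Omega$. Differentiating the minimal equation of $g_j$ over $\mathbb C(u_j,v_j)$ shows that $\nabla g_j$ lies in the span of $\nabla u_j$ and $\nabla v_j$. Every element of $L_\ell$ is thus $2$-accessible, and Theorem 4.2 applies. ∎

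The case $m=4$ of Theorem B concerns the four-parameter normal form that Hilbert [9] gave for the equation of degree nine. The two-parameter normal form of the sextic is also covered by Theorem 4.2.

**(7.2) EXAMPLE.** *Near the point $(a,b)=(-3\cdot2^{-2/3},0)$, the polynomial $T^6+aT^2+bT+1$ has a holomorphic root that is not a holomorphic superposition of functions of one variable, sums and products.*

**Proof.** Put $s=2^{-1/3}$. At the given point, the polynomial is $(T^2-s)^2(T^2+2s)$, which has two double roots and two simple roots. Apply Theorem 4.2 and Lemma 2.1 to either simple root. ∎

Theorem C yields an example that is analytic on the whole of its natural domain. Recall that a square matrix with positive entries has a simple positive eigenvalue of largest modulus, its **Perron root**.

**(7.3) EXAMPLE.** *For $n\ge4$, there is a positive $n\times n$ matrix near which the Perron root is not a smooth superposition of functions of fewer than $n/2$ variables.*

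**Proof.** Let $J$ be the matrix with all entries equal to $1/n$, so that $J$ is a projection of rank one. Let $H$ be a real matrix that vanishes on the image of $J$ and acts as a single nilpotent Jordan block on the kernel of $J$. For small $\epsilon>0$, the matrix $J+\epsilon H$ is positive, and its minimal polynomial is $T^{n-1}(T-1)$.

Write $\Gamma(a)$ for the companion matrix of $T^n+a_1T^{n-1}+\cdots+a_n$, and let $P$ be as in Theorem C. Then $J+\epsilon H=B\,\Gamma(P)B^{-1}$ for some real invertible matrix $B$. For $a$ near $P$, the matrix $B\,\Gamma(a)B^{-1}$ is positive, and its Perron root is the function $f(a)$ of Theorem C. Its entries are affine functions of $a$. A smooth superposition for the Perron root would thus give one for $f$ with the same number of variables, and the result follows from Theorem C. ∎

Next, we check that Theorem C is exact for $n=4$ and $n=5$. The substitution $T=X-a_1/n$ turns the general polynomial into $X^n+c_2X^{n-2}+\cdots+c_n$, where the $c_i$ are polynomials in the coefficients and $c_2(P)=-(n-1)/(2n)$. Thus $\lambda=\sqrt{-c_2}$ is smooth and nonzero near $P$, and we can write
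$$
f=-a_1/n+\lambda\,\varphi(c_3/\lambda^3,\dots,c_n/\lambda^n),
$$
where $\varphi$ is analytic by the implicit function theorem. Functions of $n-2$ variables therefore suffice. For $n=4$ and $n=5$, this is the least integer allowed by the inequality $d\ge n/2$.

The local group alone does not obstruct a superposition. The global hypothesis in Theorem 3.1 is needed too.

**(7.4) EXAMPLE.** *There is an irreducible polynomial over $\mathbb C(x_1,x_2,x_3)$ that has a $1$-accessible root and whose splitting field over $\Omega$ is $\Omega(\sqrt{x_1},\sqrt{x_2},\sqrt{x_3})$.*

**Proof.** The irreducible cubic $T^3-T^2-x_i$ has discriminant $-x_i(4+27x_i)$, and so its Galois group over $\mathbb C(x_i)$ is $S_3$. It has a root $\psi(x_i)\in\mathbb C[[x_i]]$ with constant term $1$, and its splitting field over $\Omega$ is $\Omega(\sqrt{x_i})$. The series $\psi(x_1)+\psi(x_2)+\psi(x_3)$ is $1$-accessible. Since the variables are independent, its conjugates are the sums of one root from each cubic. Differences of these sums give all differences of roots of each cubic, and these determine the roots themselves. The minimal polynomial of this series thus has the stated splitting field. ∎

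Finally, we note two limitations of the method. The proof of Theorem 3.1 works because the local group survives every step of the tower. It says nothing at a point where all roots are simple, since there $D=1$, and for the same reason it fails if one may adjoin the square roots $\sqrt{y_j}$ of Lemma 4.1. The difference that branching makes can be seen in the general quintic, which is solvable by many-valued algebraic functions of one variable but requires smooth functions of three variables near the point of Theorem C. Also, the integer $r$ in Theorem D depends on the length. We do not know whether the function of Theorem A is a $C^1$ superposition of functions of two variables.

## REFERENCES

1. S. S. Abhyankar, Hilbert's thirteenth problem, Sémin. Congr. **2** (1997) 1–11.

2. V. I. Arnold, On functions of three variables, Dokl. Akad. Nauk SSSR **114** (1957) 679–681.

3. V. I. Arnold, Topological invariants of algebraic functions II, Funct. Anal. Appl. **4** (1970) 91–98.

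4. J. Buhler and Z. Reichstein, On the essential dimension of a finite group, Compositio Math. **106** (1997) 159–179.

5. Y. Burda, Coverings over tori and topological approach to Klein's resolvent problem, arXiv:1107.3444.

6. N. G. Chebotarev, The problem of resolvents and critical manifolds, Izv. Akad. Nauk SSSR Ser. Mat. **7** (1943) 123–146.

7. B. Farb and J. Wolfson, Resolvent degree, Hilbert's 13th problem and geometry, Enseign. Math. **65** (2019) 303–376.

8. D. Hilbert, Mathematical problems, Bull. Amer. Math. Soc. **8** (1902) 437–479.

9. D. Hilbert, Über die Gleichung neunten Grades, Math. Ann. **97** (1927) 243–250.

10. I. M. Isaacs and D. P. Moulton, Real fields and repeated radical extensions, J. Algebra **201** (1998) 429–455.

11. A. G. Khovanskii, The representability of algebroidal functions by superpositions of analytic functions and algebroidal functions of one variable, Funct. Anal. Appl. **4** (1970) 152–156.

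12. A. N. Kolmogorov, On the representation of continuous functions of many variables by superposition of continuous functions of one variable and addition, Dokl. Akad. Nauk SSSR **114** (1957) 953–956.

13. H. Kraft, R. Lötscher and G. W. Schwarz, Compression of finite group actions and covariant dimension II, J. Algebra **322** (2009) 94–107.

14. S. Lang, *Algebra*, revised third edition, Springer, New York, 2002.

15. V. Ya. Lin, Superpositions of algebraic functions, Funct. Anal. Appl. **10** (1976) 32–38.

16. A. Ostrowski, Über Dirichletsche Reihen und algebraische Differentialgleichungen, Math. Z. **8** (1920) 241–298.

17. Z. Reichstein and F. Scavia, The resolvent degree of the general polynomial of degree $n$ is at most $n-\sqrt n$, arXiv:2612.01424.

18. M. A. Stepanova, Analytic complexity of differential algebraic functions, Sb. Math. **210** (2019) 1774–1787.

19. A. G. Vitushkin, On Hilbert's thirteenth problem and related questions, Russian Math. Surveys **59** (2004) 11–25.
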